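\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On secret keys from Gaussian states:\\ entanglement is sufficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper shows that a secret key can be distilled from a bipartite Gaussian
state if and only if the state is entangled. The result holds for any finite
number of modes and includes the bound entangled states. Heterodyne detection
of each copy and two-way classical processing are enough, even if the
eavesdropper holds a purification and measures all copies jointly. The method
also applies to some non-Gaussian states, and it is illustrated by a bound
entangled state of two qutrits.
\end{abstract}

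\section{Introduction}

According to a remark recorded by Poincar\'e, everybody believes in the
Gaussian law, because experimenters take it for a theorem and mathematicians
take it for an experimental fact.\footnote{In \emph{Calcul des
probabilit\'es}, where the remark is attributed to Lippmann.} Gaussian states
of light enjoy a similar double popularity. They are easy to prepare, and
their entanglement can be read from a covariance matrix. This paper asks
whether their usefulness for cryptography can be read from it too.

Suppose that Alice and Bob share many copies of a state, and that an
eavesdropper, Eve, holds everything else. Can they agree on a secret key by
talking in public? If the state is not entangled, they cannot (Curty et al.\
2004). If they can distill pure entanglement, they can. Between these cases
lie the bound entangled states, such as the entangled states with positive
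partial transpose (PPT). Some of these yield a key (Horodecki et al.\ 2005),
while a recent preprint constructs one that does not (OpenAI 2026).

For Gaussian states, entanglement is distillable exactly when the state is not
PPT (Giedke et al.\ 2001), and bound entanglement appears as soon as each party
has two modes (Werner and Wolf 2001). The study of their secrecy was begun by
Navascu\'es et al.\ (2005). Using Gaussian measurements, they obtained a fully
secure key from sufficiently entangled states. They reached the other non-PPT
states only by making Eve measure before the reconciliation. Navascu\'es and
Ac\'{\i}n (2005) then proved that a natural generalization of the protocol
fails for all bound entangled Gaussian states.

Two questions were left. Does Gaussian bound entanglement yield a key, by any
protocol? And which Gaussian states yield a key by Gaussian measurements?

Later work gave upper bounds on the rates of Gaussian protocols (Lami et al.\
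2023). Mele et al.\ (2025) showed that a phase-insensitive one-mode Gaussian
channel can distribute a key whenever it does not break entanglement. Their
protocol distills entanglement by non-Gaussian operations, so it answers
neither question. As far as I know, no PPT Gaussian state has been shown to
yield a key. There was also a reason for pessimism about the second question:
in the standard qubit protocols, the measured data of some entangled states
contain no key (Sun et al.\ 2026).

The main result of this paper answers both questions. Every entangled Gaussian
state yields a key, and it does so after heterodyne detection of the individual
copies.

The starting point is the observation of Kargin (2005) that fidelity, which a
measurement of one copy attains, determines the error exponent of the best
joint test up to a factor of two. I apply it to Eve. It shows that a key exists
whenever the correlation between two weak signals of Alice and Bob exceeds a
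fixed multiple of Eve's information about them. The factor of two is harmless
if the ratio of these quantities can be made arbitrarily large, and most of the
work goes into doing that. Gaussian post-selection weights would do it, but
they are not normalizable. I reach them from normalizable weights by analytic
continuation.

Throughout, the copies are independent and their state is known. I prove that
the key rate is positive and do not estimate it.

Section 2 formulates the problem. Section 3 derives the criteria for a key from
the fidelity bounds. Section 4 treats a symmetric family with two modes on each
side, and Section 5 reduces the general case to this family. Section 6 gives
examples, and Section 7 concludes.

\section{Gaussian States and Secret Keys}

Let $\rho$ be the state of Alice and Bob, and let Eve hold the rest of a
purification $\psi$. The parties process $n$ copies by local operations and
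authenticated public communication. We say that they \emph{obtain a key} if,
for some $R>0$, they produce strings of $\lfloor nR\rfloor$ bits that are
equal, uniform, and independent of Eve's system and of the messages, up to a
trace distance that vanishes as $n\to\infty$.

Suppose that Alice and Bob have finitely many bosonic modes. Write
$x=(\alpha,\beta)$ for their complex amplitudes, $dx=\prod_j d^2x_j/\pi$, and
$|x\rangle=\exp(x\cdot a^\dagger)|0\rangle$ for the unnormalized coherent
vectors. The dot is the bilinear product, the star is the adjoint, and inner
products are linear in the second argument. \emph{Heterodyne detection} is the
measurement $e^{-|x|^2}|x\rangle\langle x|\,dx$. After the outcome $x$, Eve is
left with the vector $e(x)=\langle x|\psi\rangle$, and
$\langle e(x),e(x')\rangle=\langle x'|\rho|x\rangle$.

Let $\rho$ be Gaussian. Shifting the outcomes, we can assume that its mean is
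zero. Then, up to a constant factor, $\langle e(x),e(x')\rangle$ equals
\begin{equation}
K(x,x')=\exp\left(h(x)+\overline{h(x')}+x'^{*}Gx\right),  \label{kernel}
\end{equation}
where $h$ is a holomorphic quadratic form and $G\geq0$. Both $h$ and $G$ are
determined by the real quadratic form
\begin{equation}
q(x)=\log K(x,x)=2\re h(x)+x^{*}Gx.
\end{equation}

It is convenient to forget about normalization. A \emph{source} is any
continuous family of vectors $e(\alpha,\beta)$, and its \emph{kernel} is
$\langle e(x),e(x')\rangle$. A source with kernel (\ref{kernel}) is called the
\emph{Gaussian source with form} $q$. For measures or densities $f$ and $g$,
put
\begin{equation}
\omega[f,g]=\iint|e(\alpha,\beta)\rangle\langle e(\alpha,\beta)|\,
f(d\alpha)\,g(d\beta).
\end{equation}
If $f$ and $g$ are non-negative, this is Eve's unnormalized state after Alice
and Bob post-select their outcomes with these weights. They announce only
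whether they accept, and the outcomes stay private.

\section{Fidelity Bounds and Advantage Distillation}

The fidelity of non-negative trace class operators is
$F(\omega,\omega')=\|\sqrt\omega\sqrt{\omega'}\|_1$. It is continuous in trace
norm, multiplicative under tensor products, and non-decreasing under partial
trace. We need the two facts on which the bounds of Kargin (2005) rest. First,
\begin{equation}
F(\omega,\omega')=\inf\sum_j\sqrt{\tr M_j\omega\;\tr M_j\omega'},  \label{fc}
\end{equation}
where the infimum is over orthogonal measurements with finitely many outcomes
(Fuchs and Caves 1995). Second, every joint test between $N$ copies of two
equally likely states with fidelity $F$ has error probability at least
\begin{equation}
\tfrac12\left(1-\sqrt{1-F^{2N}}\right)\geq\tfrac14F^{2N}  \label{fg}
\end{equation}
(Fuchs and van de Graaf 1999). Both facts extend to infinite dimension by
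compression to finite-dimensional subspaces.

The next proposition is essentially known. The protocol is the repetition
protocol of Maurer (1993), symmetrized as in Gohari et al.\ (2020), and the
fidelity condition is that of Tan et al.\ (2020). See Stasiuk et al.\ (2022)
for a version with the Chernoff exponent.

\begin{proposition}
\label{key}Suppose that each party has two randomized rules for accepting a
sample on the basis of his or her own outcomes. Let $\omega_{kl}$ be Eve's
subnormalized state when Alice uses rule $k$, Bob uses rule $l$, and both
accept. Let $P_{kl}=\tr\omega_{kl}$. If
\begin{equation}
F(\omega_{00},\omega_{11})^4>P_{00}P_{11}P_{01}P_{10},  \label{adv}
\end{equation}
then the parties obtain a key by classical processing of their outcomes.
\end{proposition}

\textbf{Proof:} Alice draws a private uniform bit $k$. She applies rule $k$ to
$N$ samples and rule $1-k$ to $N$ more, and announces whether all were
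accepted. Bob does the same with his own bit $l$. Put
\[
\theta=\frac{P_{01}P_{10}}{P_{00}P_{11}},\qquad
\phi=\frac{F(\omega_{00},\omega_{11})^4}{(P_{00}P_{11})^2},
\]
so that $\theta<\phi\leq1$. Given that both accept, $k$ is uniform and
$\Pr(k\neq l)=\theta^N/(1+\theta^N)$. Given also $k=l$, Eve's state is
proportional to $(\omega_{00}\otimes\omega_{11})^{\otimes N}$ or to
$(\omega_{11}\otimes\omega_{00})^{\otimes N}$. By (\ref{fg}) she guesses $k$
wrongly with probability at least $\phi^N/8$.

Conditional entropy is at least conditional min-entropy, so
$H(k|\mathrm{Eve})\geq\phi^N/8$. On the other hand, $H(k|l)=o(\phi^N)$. For
large $N$ the difference is positive, and error correction and privacy
amplification on the accepted blocks give a key (Devetak and Winter 2005; for
an infinite-dimensional Eve, Furrer et al.\ 2011 and Berta et al.\ 2016).

QED.

Let us say that a source \emph{has an advantage} if (\ref{adv}) holds for
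$\omega_{kl}=\omega[f_k,g_l]$, with some finitely supported non-negative
measures $f_0,f_1,g_0,g_1$. Inequality (\ref{adv}) is strict, and it is
homogeneous in each measure. This has several consequences.

(a) Finite support is immaterial. Measures with finite $P_{kl}$ can be
truncated and replaced by Riemann sums. Conversely, atoms can be smeared into
bounded densities with compact support. Multiplied by $e^{|\alpha|^2}$ or
$e^{|\beta|^2}$ and by a small constant, such densities are acceptance
probabilities for heterodyne outcomes, so Proposition \ref{key} applies.

(b) If the kernels of a sequence of sources converge pointwise to the kernel of
a source with an advantage, then almost all sources in the sequence have an
advantage. Indeed, both sides of (\ref{adv}) are continuous functions of a
finite Gram matrix.

(c) Multiplying $e(\alpha,\beta)$ by a non-vanishing function of $\alpha$, or
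of $\beta$, does not affect the property. If $e(L\alpha,M\beta)$ has an
advantage for some linear maps $L$ and $M$, then so does $e$.

(d) If $e(\alpha,\beta)\otimes v(\alpha)\otimes v'(\beta)$ has an advantage for
some non-zero vectors $v(\alpha)$ and $v'(\beta)$, then so does $e$. This
follows by taking a partial trace.

Next we specialize to pairs of rules that differ only slightly. The resulting
inequality is a relative of the entanglement criteria based on Fisher
information (Li and Luo 2013).

\begin{proposition}
\label{weak}Suppose that a source has no advantage. Let $f,g\geq0$ be such that
$\sigma=\omega[f,g]$ is injective and of trace class. Let $U(\alpha)$ and
$V(\beta)$ be bounded complex functions, and suppose that
\[
\omega[Uf,g]=\sigma^{1/4}X\sigma^{1/4},\qquad
\omega[f,Vg]=\sigma^{1/4}Y\sigma^{1/4}
\]
for Hilbert--Schmidt operators $X$ and $Y$. Then
\begin{equation}
\left|\tr\omega[Uf,Vg]\right|\leq8\left(\|X\|_2^2+\|Y\|_2^2\right).
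\end{equation}
\end{proposition}

\textbf{Proof:} Assume first that $U$ and $V$ are real. Take
$f_k=(1+(-1)^k\delta U)f$ and $g_l=(1+(-1)^l\delta V)g$ with a small
$\delta>0$. The average of the four numbers $P_{kl}$ is $\tr\sigma$. Since
(\ref{adv}) fails, $F(\omega_{00},\omega_{11})\leq\tr\sigma$. With
$\Delta=\sigma^{1/4}(X+Y)\sigma^{1/4}$ we have
\[
\omega_{00}-\omega_{11}=2\delta\Delta,\qquad
\omega_{00}+\omega_{11}=2\sigma+2\delta^2\omega[Uf,Vg]\geq\sigma.
\]
For an orthogonal measurement $\{M_j\}$, let $p_j=\tr M_j\omega_{00}$ and
$p_j'=\tr M_j\omega_{11}$. Then
\[
\sum_j\left(\sqrt{p_j}-\sqrt{p_j'}\right)^2
\leq\sum_j\frac{(p_j-p_j')^2}{p_j+p_j'}\leq4\delta^2\chi,\qquad
\chi=\sum_j\frac{(\tr M_j\Delta)^2}{\tr M_j\sigma}.
\]
The operator $T=\sum_j(\tr M_j\Delta/\tr M_j\sigma)M_j$ satisfies
$\tr T\Delta=\tr\sigma T^2=\chi$. Also
$\|\sigma^{1/4}T\sigma^{1/4}\|_2^2\leq\tr\sigma T^2$. Hence
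$\chi\leq\|X+Y\|_2\sqrt\chi$, and (\ref{fc}) gives
\[
F(\omega_{00},\omega_{11})\geq
\tr\sigma+\delta^2\tr\omega[Uf,Vg]-2\delta^2\|X+Y\|_2^2.
\]
Applying this to $V$ and to $-V$ proves the claim with the constant $4$.

For complex $U$ and $V$, add the four inequalities for their real and imaginary
parts. These parts correspond to the Hermitian and anti-Hermitian parts of $X$
and $Y$, whose squared norms add up to $\|X\|_2^2$ and $\|Y\|_2^2$.

QED.

\section{Symmetric Sources}

In this section $\alpha,\beta\in\mathbb C^2$ and
$\epsilon(x)=\alpha_1\beta_2-\alpha_2\beta_1$. A $2\times2$ matrix $M$ acts on
$x$ by taking linear combinations of $\alpha$ and $\beta$, so that
$\epsilon(Mx)=\det M\,\epsilon(x)$. Note also that $2|\epsilon(x)|\leq|x|^2$.
The goal is to prove that there is an advantage for the Gaussian source with
\begin{equation}
q(x)=2z\re\epsilon(x)+x^{*}Gx,\qquad
G=\begin{pmatrix}1&w\\w&1\end{pmatrix},  \label{sym}
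\end{equation}
whenever $0\leq w<1$ and $z>B$, where $B=\sqrt{1-w^2}$.

\subsection{Generalities}

We can take Eve's space to be the space $\mathcal E$ of entire functions on
$\mathbb C^4$ with finite norm
$\|\Phi\|^2=B^4\int|\Phi|^2e^{-q}dx$. Up to the factor $e^{z\epsilon}$ and a
change of variables, this is the Fock space of Bargmann (1961). Its reproducing
kernel is $K$. Thus $e(x)=K(\cdot,x)$ and $\langle e(x),\Phi\rangle=\Phi(x)$.

Two Gaussian integrals will be used. If $\re\tau$ and $\re s$ exceed
$\zeta\geq0$, and $D=\tau s-\zeta^2$, then for $u=(u_A,u_B)$ and $v=(v_A,v_B)$
in $\mathbb C^4$,
\begin{multline}
\int\exp\left(-\tau|\alpha|^2-s|\beta|^2+2\zeta\re\epsilon(x)
+u\cdot\bar x+v\cdot x\right)dx\\
=\frac1{D^2}\exp\frac{s\,u_A\cdot v_A+\tau\,u_B\cdot v_B
+\zeta\epsilon(u)+\zeta\epsilon(v)}{D}.  \label{gauss}
\end{multline}
To check this, integrate over the pairs $(\alpha_1,\bar\beta_2)$ and
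$(\alpha_2,\bar\beta_1)$ separately. Next, put $\kappa=\sqrt{w^2+z^2}>1$. The
real bilinear form $\re(z\epsilon(x)+w\alpha^{*}\beta)$ is given by $\kappa$
times an orthogonal matrix. Hence, for $\re\tau,\re s>1+\kappa$,
\begin{equation}
P(\tau,s):=\int e^{-\tau|\alpha|^2-s|\beta|^2+q(x)}dx
=\left((\tau-1)(s-1)-\kappa^2\right)^{-2}.  \label{P}
\end{equation}
We use the right-hand side to define $P$ elsewhere.

Put $t_*=z-B>0$. Since $z^2-B^2=\kappa^2-1$ and $z+B\leq\kappa+1$, we have
\begin{equation}
t_*\geq\kappa-1.  \label{tstar}
\end{equation}
Fix a number $t_0$ so large that $t_0>1+\kappa$ and $t_0>z+\sqrt{2t_0}$. A
\emph{weight} is a function
\begin{equation}
f(\alpha)=p(|\alpha|^2)e^{-t|\alpha|^2},\qquad t_*<t\leq t_0,  \label{weight}
\end{equation}
where $p$ is a real polynomial with $p\geq1$ on $[0,\infty)$. It defines the
quadratic form
\begin{equation}
\sigma_f(\Phi)=\int|\Phi(x)|^2f(\alpha)f(\beta)\,dx
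\end{equation}
on $\mathcal E$, which is closed by Fatou's lemma. We write $\sigma_t$ if
$p=1$. For $t=t_0$ this is the form of the trace class operator $\omega[f,f]$.
For smaller $t$ it may be unbounded.

Why consider such weights? The left-hand side in Proposition \ref{weak} depends
only on the signals $Uf$ and $Vg$, and a larger $\sigma$ hides these signals
better. As $t$ approaches $t_*$, the form $\sigma_t$ blows up, because an entire
function cannot obey two incompatible Gaussian bounds. This is the mechanism of
the uncertainty principle of Hardy (1933). The next subsection measures the
effect.

\subsection{Bounds}

For $t_*<t\leq t_0$ define
\begin{equation}
y=\frac z{B+t},\quad\zeta=ty,\quad c=t^2(1-y^2),\quad
\Gamma=\sqrt{t(1-y^2)}\;G^{1/2},\quad b=\sqrt{\det\Gamma}.  \label{param}
\end{equation}
Then $0<y<1$, $\zeta<z$, $b^2=t(1-y^2)B$, and
$b\leq\|\Gamma\|\leq\sqrt{2t_0}$. Let
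\begin{equation}
K_t(x,x')=c\exp\left(\zeta\epsilon(x)+\zeta\overline{\epsilon(x')}
+x'^{*}\Gamma x\right).
\end{equation}

For an injective, non-negative, self-adjoint operator $S$,
\begin{equation}
\|S^{-1/4}v\|^2=\frac1\pi\int_0^\infty
\langle v,(S+\lambda)^{-1}v\rangle\,\lambda^{-1/2}d\lambda.  \label{root}
\end{equation}
In particular, this quantity decreases when $S$ increases in the sense of forms.

\begin{proposition}
\label{rootbound}Every form $\sigma_f$ is densely defined, and so corresponds
to an injective self-adjoint operator. For every finite sum
$v=\sum_j\lambda_je(x_j)$,
\begin{equation}
\|\sigma_t^{-1/4}v\|^2\leq\sum_{i,j}\bar\lambda_i\lambda_jK_t(x_i,x_j).
\label{rb}
\end{equation}
\end{proposition}

\textbf{Proof:} Write $\Phi=e^{\zeta\epsilon}\Psi$. Up to a constant,
$\|\Phi\|^2$ and $\sigma_t(\Phi)$ are $\int|\Psi|^2e^{-q_1}dx$ and
$\int|\Psi|^2e^{-q_2}dx$, where
\[
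q_1=x^{*}Gx+2yB\re\epsilon,\qquad q_2=t\left(|x|^2-2y\re\epsilon\right).
\]
Here we used $z-\zeta=yB$. Both forms are positive definite, because $y<1$ and
$x^{*}Gx\geq2B|\epsilon(x)|$. The functions $\varphi_u=K_t(\cdot,u)$,
$u\in\mathbb C^4$, correspond to exponentials $\Psi$ of linear functions. So
they lie in $\mathcal E$ and in the domain of $\sigma_f$, for every weight $f$
with this $t$. Let $\mathcal D$ be their span.

We claim that $\mathcal D$ is a core for the form $\sigma_t$. Let $\Psi$ have
both norms finite, and put $\Psi_\eta(x)=\Psi(\eta x)$. For $0<\eta<1$, each
norm of $\Psi_\eta$ is at most $\eta^{-4}$ times that of $\Psi$. Together with
pointwise convergence, this gives $\Psi_\eta\to\Psi$ in both norms as
$\eta\uparrow1$. The reproducing kernels give $|\Psi|\leq Ce^{q_j/2}$ for
$j=1,2$. Hence $\eta\mapsto\Psi_\eta$ is holomorphic, for the sum of the two
norms, in a complex neighborhood of $[0,1)$. Its Taylor coefficients at zero
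are polynomials, and these are limits of linear combinations of exponentials.
A continuous functional that vanishes on the exponentials therefore vanishes on
every $\Psi_\eta$, and hence on $\Psi$. This proves the claim. The same argument
with $q_1$ alone shows that $\mathcal D$ is dense in $\mathcal E$.

Now apply (\ref{gauss}) with $\tau=s=t$, so that $D=c$. Since $t\Gamma^2/c=G$
and $\zeta(1+b^2/c)=z$, we get
\[
\int\overline{\varphi_u}\,\varphi_{u'}\,e^{-t|x|^2}dx=K(u,u')
=\langle e(u),e(u')\rangle.
\]
So $A\varphi_u=e(u)$ defines a linear operator on $\mathcal D$ with
$\|A\varphi\|^2=\sigma_t(\varphi)$. It is symmetric and non-negative, because
$\langle\varphi_u,A\varphi_{u'}\rangle=K_t(u,u')$. Its Friedrichs extension
$\hat A$ has dense range and is therefore injective. Since $\mathcal D$ is a
core, $\hat A^2\leq\sigma_t$ in the sense of forms. For $v=A\varphi$, formula
(\ref{root}) gives
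\[
\|\sigma_t^{-1/4}v\|^2\leq\|\hat A^{-1/2}v\|^2=\langle\varphi,A\varphi\rangle,
\]
which is (\ref{rb}).

QED.

On the span of the operators $|e(x)\rangle\langle e(x')|$ we can now define the
norm
\begin{equation}
\|\Delta\|_f=\|\sigma_f^{-1/4}\Delta\,\sigma_f^{-1/4}\|_2.
\end{equation}
Let $\mathcal H_f$ be the completion, written $\mathcal H_t$ if $p=1$. If
$f\leq f'$, then by (\ref{root}) the identity map extends to a contraction
$\mathcal H_f\to\mathcal H_{f'}$. We use the same symbol for a vector and for
its image.

If weights $f_N$ increase pointwise to a weight $f'$, then
\begin{equation}
\|\Delta\|_{f_N}\downarrow\|\Delta\|_{f'}\qquad
\text{for every }\Delta\in\mathcal H_{f_1}.  \label{mono}
\end{equation}
Indeed, the resolvents of an increasing sequence of closed forms converge
strongly to the resolvent of the limit form (Simon 1978). By (\ref{root}),
(\ref{rb}) and dominated convergence, (\ref{mono}) holds on the span of the
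$|e(x)\rangle\langle e(x')|$. It extends to the completion because all the maps
are contractions.

Consider the integral
\begin{equation}
\Omega(\tau,s)=\int e^{-\tau|\alpha|^2-s|\beta|^2}
|e(x)\rangle\langle e(x)|\,dx.  \label{Omega}
\end{equation}
By (\ref{rb}), the norm of $|e(x)\rangle\langle e(x)|$ in $\mathcal H_t$ is at
most $c\exp((z+\sqrt{2t_0})|x|^2)$. So, for $(\tau,s)$ near $(t_0,t_0)$, the
integral converges absolutely in every $\mathcal H_t$ and is holomorphic.

We will continue it along the following path $\gamma$ in $\mathbb C^2$. The
path first runs through the points $(t_0e^{i\theta},t_0)$,
$0\leq\theta\leq\pi$. It then runs through the points $(-s,s)$, as $s$
decreases from $t_0$ towards $t_*$.

\begin{proposition}
\label{cont}Let $t_*<t\leq t_0$. As a function with values in $\mathcal H_t$,
$\Omega$ continues analytically along $\gamma$ up to the point $(-t,t)$, and
\begin{equation}
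\|\Omega(-t,t)\|_t\leq\frac{c}{(t^2+\zeta^2-b^2)^2}.  \label{final}
\end{equation}
The continuation is holomorphic in a bidisc around each point of this part of
$\gamma$. The radius can be chosen uniformly for $t$ in a compact subinterval
of $(t_*,t_0]$.
\end{proposition}

\textbf{Proof:} In the standard Fock space over $\mathbb C^4$, the functions
\[
k_x(\xi)=\sqrt c\,\exp\left(\zeta\overline{\epsilon(x)}
+\xi\cdot\Gamma^{1/2}\bar x\right)
\]
have Gram matrix $K_t$ and span a dense subspace. By (\ref{rb}), the map
$|k_x\rangle\langle k_{x'}|\mapsto|e(x)\rangle\langle e(x')|$ extends to a
contraction from the Hilbert--Schmidt operators to $\mathcal H_t$. So it is
enough to treat (\ref{Omega}) with $k_x$ in place of $e(x)$.

Identify the Hilbert--Schmidt operators with the Fock space over $\mathbb C^8$.
By (\ref{gauss}), the integral becomes the function
$D^{-2}\exp(\frac12\xi^TC\xi)$ of $\xi\in\mathbb C^8$, where
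$D=\tau s-\zeta^2$ and
\[
C=\frac1D\left[\Gamma^{1/2}\begin{pmatrix}s&0\\0&\tau\end{pmatrix}
\Gamma^{1/2}\otimes I\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}
+\zeta b\,E\otimes E\otimes I\right],\quad
E=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The three tensor factors refer to the party, the mode, and the choice of ket or
bra. For symmetric $C$ with $\|C\|<1$, the function $\exp(\frac12\xi^TC\xi)$
lies in the Fock space and depends holomorphically on $C$. Its squared norm is
$\det(I-C^{*}C)^{-1/2}$ (Folland 1989, Appendix A). It remains to check that
$D\neq0$ and $\|C\|<1$ along the path.

On the semicircle, $|D|\geq t_0^2-\zeta^2>0$ and
\[
\|C\|\leq\frac{t_0\|\Gamma\|+\zeta b}{t_0^2-\zeta^2}
\leq\frac{\sqrt{2t_0}}{t_0-z}<1.
\]
On the segment, $\tau=-s$ with $s\geq t$, and $D=-(s^2+\zeta^2)$. The matrix
$\Gamma^{1/2}$ is symmetric with equal diagonal entries, so
$\Gamma^{1/2}\,\mathrm{diag}(1,-1)\,\Gamma^{1/2}=b\,\mathrm{diag}(1,-1)$. The
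two terms in the bracket are then $sb$ and $\zeta b$ times anticommuting
Hermitian involutions. Hence
\[
C^{*}C=\frac{b^2}{s^2+\zeta^2}\,I.
\]
This is less than $I$, because $z>B$ implies
\[
b^2-\zeta^2=t\left(B-\frac{z^2}{B+t}\right)<\frac{t^2B}{B+t}<s^2.
\]
The squared norm of the integral is therefore
\[
\frac{c^2}{D^4}\left(1-\frac{b^2}{s^2+\zeta^2}\right)^{-4}
=\frac{c^2}{(s^2+\zeta^2-b^2)^4},
\]
where the factor $c^2$ comes from the normalization of $k_x$, which multiplies
the function above by $c$. Taking $s=t$ gives (\ref{final}). The conditions
$D\neq0$ and $\|C\|<1$ are open in $(t,\tau,s)$, so the last assertion follows
by compactness.

QED.

\subsection{The Advantage}

\begin{theorem}
\label{symthm}The source (\ref{sym}) has an advantage whenever $0\leq w<1$ and
$z>\sqrt{1-w^2}$.
\end{theorem}

\textbf{Proof:} Suppose that it does not. Fix $t_1\in(t_*,t_0)$ and stop the
path $\gamma$ at $(-t_1,t_1)$. By (\ref{P}) and (\ref{tstar}), $P$ is
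holomorphic near $(\tau,\tau)$ for every point $(\tau,t)$ of the path. Call
such a point \emph{good} if
\begin{equation}
\left|r(-\partial_1)r(-\partial_2)P(\tau,\tau)\right|\leq
16\left\|r(-\partial_1)p(-\partial_2)\Omega(\tau,t)\right\|_f^2  \label{good}
\end{equation}
for every complex polynomial $r$ and every weight
$f=p(|\alpha|^2)e^{-t|\alpha|^2}$ with this $t$. Here $\Omega$ is the
continuation with values in $\mathcal H_t$, and $\partial_1,\partial_2$ are the
partial derivatives.

\emph{The initial point is good.} Let $\tau=t=t_0$. Apply Proposition
\ref{weak} with $g=f$, and with both $U$ and $V$ equal to
$r(|\cdot|^2)/p(|\cdot|^2)$ in a large ball and to zero outside. The operator
$X$ is the integral of
$|\sigma_f^{-1/4}e(x)\rangle\langle\sigma_f^{-1/4}e(x)|$ against
$U(\alpha)f(\alpha)f(\beta)$, and similarly for $Y$. The substitution
$(\alpha,\beta)\mapsto(i\beta,i\alpha)$ preserves $K$ and $f(\alpha)f(\beta)$,
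so $\|X\|_2=\|Y\|_2$. Let the ball grow. By dominated convergence in (\ref{P})
and (\ref{Omega}), we obtain (\ref{good}).

\emph{Goodness propagates.} Let $(\tau,t)$ be good, and let $(\tau',t')$ lie a
little further along the path, so that $t'\leq t$. Take the step so short that
the arc between the two points stays in the bidisc of Proposition \ref{cont},
and $(\tau',\tau')$ lies in a bidisc around $(\tau,\tau)$ on which $P$ is
holomorphic. Let $T_N$ be the Taylor polynomial of degree $N$ of the
exponential function. Given $r$ and $p$, put
\[
r_N(\nu)=r(\nu)\,T_N((\tau-\tau')\nu),\qquad
p_N(\nu)=p(\nu)\,T_N((t-t')\nu).
\]
Since $t-t'\geq0$, the functions $f_N=p_N(|\alpha|^2)e^{-t|\alpha|^2}$ are
weights, and they increase to $f'=p(|\alpha|^2)e^{-t'|\alpha|^2}$.

Write (\ref{good}) at $(\tau,t)$ for $r_N$ and $p_N$. The new differential
operators produce partial sums of Taylor series. So the left-hand side tends to
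$|r(-\partial_1)r(-\partial_2)P(\tau',\tau')|$, and the vector $\Delta_N$ on
the right-hand side tends in $\mathcal H_t$ to
\[
\Delta=r(-\partial_1)p(-\partial_2)\Omega(\tau',t').
\]
By (\ref{mono}),
\[
\|\Delta_N\|_{f_N}\leq\|\Delta_N-\Delta\|_t+\|\Delta\|_{f_N}
\longrightarrow\|\Delta\|_{f'}.
\]
The contraction $\mathcal H_t\to\mathcal H_{t'}$ takes the continuation of
$\Omega$ in the first space to its continuation in the second, because it does
so near $(t_0,t_0)$. Hence $(\tau',t')$ is good.

\emph{The contradiction.} The permitted step length is bounded below, so
$(-t_1,t_1)$ is good. Take $r=p=1$ there. By (\ref{P}) and (\ref{final}),
\[
\frac1{(t_1+1)^4}\leq P(-t_1,-t_1)\leq\frac{16c^2}{(t_1^2+\zeta^2-b^2)^4},
\]
where the parameters (\ref{param}) are evaluated at $t_1$. Now let
$t_1\downarrow t_*$. Then $y\to1$, so $c\to0$, $b\to0$ and $\zeta\to t_*>0$.
The right-hand side tends to zero, and the left-hand side does not.

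QED.

\section{General States}

A centered Gaussian random vector $(\alpha,\beta)$ has \emph{circular
marginals} if $\mathbb E\,\alpha\alpha^T=0$ and $\mathbb E\,\beta\beta^T=0$.
Call it a \emph{witness} for $q$ if, in addition,
$\mathbb E\,q(\alpha,\beta)<0$. The next proposition restates, in terms of $q$,
the separability criterion of Werner and Wolf (2001) and its dual (Hyllus and
Eisert 2006).

\begin{proposition}
\label{wit}The form $q$ of an entangled Gaussian state has a witness.
\end{proposition}

\textbf{Proof:} Let $\mathcal L$ be the space of forms
$2\re(h_A(\alpha)+h_B(\beta))$, where $h_A$ and $h_B$ are holomorphic quadratic
forms. Suppose that $q'=q+2\re(h_A+h_B)$ is non-negative. Then
$e^{q'(x)}=\mathbb E\,e^{2\re\xi\cdot x}$ for a Gaussian vector $\xi$, and
\[
\langle x|\rho|x\rangle=\mathrm{const}\cdot\mathbb E
\left|\exp\left(\xi\cdot x-h_A(\alpha)-h_B(\beta)\right)\right|^2.
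\]
The left-hand side is integrable against $e^{-|x|^2}dx$. So the function under
the modulus almost surely lies in the Fock space, where it represents a product
vector. A state is determined by the function $\langle x|\rho|x\rangle$, and
therefore $\rho$ is a mixture of product states.

Thus, for an entangled state, $q$ lies outside the sum of $\mathcal L$ and the
cone of non-negative forms. This sum is closed, because the forms in
$\mathcal L$ are traceless. A separating functional is a real covariance matrix
that annihilates $\mathcal L$ and is negative on $q$. This is the covariance of
a witness.

QED.

\begin{theorem}
\label{red}If $e$ is a Gaussian source whose form has a witness, then the
source $e(\alpha^{(1)},\beta^{(1)})\otimes\dots\otimes
e(\alpha^{(16)},\beta^{(16)})$ has an advantage.
\end{theorem}

\textbf{Proof:} Write the witness as $(L\alpha',M\beta')$, where $L$ and $M$
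are complex linear maps and $\alpha',\beta'$ are standard circular vectors in
the same space $\mathbb C^N$. The real cross-covariance of $\alpha'$ and
$\beta'$, suitably normalized, is a contraction, and $\mathbb E\,q$ is an
affine function of it. The extreme points of the set of contractions are the
orthogonal matrices. So there is a real orthogonal map $T$ of $\mathbb C^N$
such that the real form
\[
\tilde q(\xi)=q(L\xi,MT\xi)
\]
has negative trace. Pass to two copies of the source, replacing $q,L,M,T$ by
their direct sums with themselves.

Let $J$ be multiplication by $i$, and let $J'=T^{-1}JT$. The symmetric operator
$JJ'+J'J$ commutes with $J$ and $J'$. Consider an eigenspace, with eigenvalue
$-2\cos\theta$. On it, the antisymmetric operator $J''=J'-J\cos\theta$
anticommutes with $J$, and its square is $-\sin^2\theta$. If $\sin\theta\neq0$,
then $J$ and $J''/\sin\theta$ generate an action of the quaternions
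$\mathbb H$. If $\sin\theta=0$, then $J'=\pm J$, and the real dimension of the
eigenspace is divisible by four because we took two copies.

In both cases the eigenspace is an orthogonal sum of copies of $\mathbb H$, on
which $J$ and $J'$ act by left multiplication by imaginary units. On one of
these copies $\tilde q$ has negative trace. From now on $\mathbb H$ denotes
this copy.

The group $\mathcal Q=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ acts on
$\mathbb H$ by right multiplication, and this action commutes with $J$ and
$J'$. For either complex structure, it is the unique two-dimensional
irreducible representation of $\mathcal Q$. Realize $\mathcal Q$ in $SU(2)$,
and choose equivariant complex linear isomorphisms
$\iota:\mathbb C^2\to(\mathbb H,J)$ and $\iota':\mathbb C^2\to(\mathbb H,J')$.
The maps $L\iota$ and $MT\iota'$ are complex linear. Hence
\[
q_0(\alpha,\beta)=\sum_{g\in\mathcal Q}q(L\iota g\alpha,\,MT\iota'g\beta)
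\]
is the form of a Gaussian source obtained from sixteen copies of $e$ by local
linear substitutions. By (c), it is enough to find an advantage for $q_0$.

The form $q_0$ is invariant under $\mathcal Q$. By Schur's lemma, the invariant
sesquilinear forms on $\mathbb C^2$ are the multiples of the inner product, and
the invariant bilinear forms are the multiples of $\epsilon$. Therefore
\[
q_0=a_A|\alpha|^2+a_B|\beta|^2+2\re\left(z\epsilon(x)+w\alpha^{*}\beta\right),
\]
with $a_A,a_B\geq0$ and $|w|^2\leq a_Aa_B$. At the point
$(\iota^{-1}1,\iota'^{-1}1)$, the value of $q_0$ is twice the trace of
$\tilde q$ on $\mathbb H$, which is negative. Since
$|\epsilon(x)|^2+|\alpha^{*}\beta|^2=|\alpha|^2|\beta|^2$, it follows that
$|z|^2+|w|^2>a_Aa_B$.

By (d), we may give Eve the additional coherent vectors $|\eta\alpha\rangle$
and $|\eta\beta\rangle$. This adds $\eta^2$ to $a_A$ and $a_B$. For small
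$\eta>0$ we then have $|w|^2<a_Aa_B<|z|^2+|w|^2$. Multiplying $\alpha$ and
$\beta$ by complex constants, we can make $a_A=a_B=1$, $w\geq0$ and $z>0$. Now
Theorem \ref{symthm} applies.

QED.

The main result follows.

\begin{theorem}
\label{main}For a bipartite Gaussian state with finitely many modes, the
following statements are equivalent.

(i) The state is entangled.

(ii) Alice and Bob obtain a key by heterodyne detection of each copy and
two-way classical processing.

(iii) Alice and Bob obtain a key by arbitrary local operations and public
communication.
\end{theorem}

\textbf{Proof:} Assume (i). By Proposition \ref{wit} and Theorem \ref{red}, the
heterodyne source of sixteen copies has an advantage. Then (a) and Proposition
\ref{key} give (ii). Clearly (ii) implies (iii). Finally, if the state is a
mixture of product states, Eve can measure her purification so as to learn
which product state occurred. Given her outcomes and the messages, Alice and
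Bob are independent, and no key is possible (Curty et al.\ 2004).

QED.

Gaussian sources also arise as limits of non-Gaussian ones. This gives a test
for a key that requires only the computation of a Hessian.

\begin{theorem}
\label{local}Let $\rho$ be a bipartite state of finite dimension. Let
$u(\alpha)$ and $v(\beta)$ be entire functions with values in the spaces of
Alice and Bob. Suppose that
\[
\langle u(\alpha)\otimes v(\beta)|\,\rho\,|u(\alpha)\otimes v(\beta)\rangle
\]
is positive at zero, and let $q$ be the quadratic term in the Taylor series of
its logarithm. If $q$ has a witness, then Alice and Bob obtain a key from
$\rho$ by measuring each copy separately and processing the outcomes
classically.
\end{theorem}

\textbf{Proof:} Let $e(x)=\langle u(\alpha)\otimes v(\beta)|\psi\rangle$. Its
kernel is holomorphic in $x$ and antiholomorphic in $x'$. Up to terms of third
order, the logarithm of the kernel is
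\[
\mathrm{const}+\ell(x)+\overline{\ell(x')}+h(x)+\overline{h(x')}+x'^{*}Gx,
\]
where $\ell$ is linear and $q=2\re h+x^{*}Gx$. Consider the sources
$e(x/\sqrt n)^{\otimes n}$. A linear function is a sum of a function of
$\alpha$ and a function of $\beta$, so by (c) we can remove the constant and
linear terms. The resulting kernels converge pointwise to (\ref{kernel}). The
limit is a positive kernel, so $G\geq0$.

By Theorem \ref{red} and (b), sixteen copies of $e(x/\sqrt n)^{\otimes n}$ have
an advantage for some $n$. Alice's measures $f_0$ and $f_1$ involve only
finitely many vectors $u(\alpha/\sqrt n)$. On each copy she uses a measurement
that has a small multiple of $|u\rangle\langle u|$ as an outcome for each of
these vectors, and one more outcome for the remainder. On a block of $16n$
copies, she accepts the sequences of outcomes that correspond to the atoms of
$f_k$, with probabilities proportional to their masses. Bob does the same, and
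Proposition \ref{key} applies.

QED.

\section{Illustration}

Suppose that Alice sends coherent states with Gaussian modulation through a
known Gaussian channel, Bob uses heterodyne detection, and Eve keeps the
environment. This is the setting of Weedbrook et al.\ (2004). It is equivalent
to heterodyne detection on both sides of a Gaussian state, which is entangled
unless the channel breaks entanglement. By Theorem \ref{main}, the data contain
a key for every other channel. For a lossy line, this allows any positive
transmissivity and any excess noise below two shot-noise units at the input
(see Holevo 2008). The threshold that Mele et al.\ (2025) reach by entanglement
distillation is thus reached by classical processing alone. The conclusion also
holds for PPT channels that do not break entanglement, although no entanglement
can be distilled from them.

For a non-Gaussian example, take the state of two qutrits
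\begin{equation}
\rho\propto\sum_{j,k}|jj\rangle\langle kk|
+\mu\sum_j|j,j+1\rangle\langle j,j+1|
+\nu\sum_j|j,j-1\rangle\langle j,j-1|,
\end{equation}
where the indices are modulo three, $\mu=a/2$ and $\nu=(5-a)/2$. It is PPT and
entangled for $3<a\leq4$ (Horodecki et al.\ 1999).

Apply Theorem \ref{local} with $u(\alpha)=\sum_je^{\alpha_j}|j\rangle$ and
$v(\beta)=\sum_je^{\beta_j}|j\rangle$, where
$\sum_j\alpha_j=\sum_j\beta_j=0$. Write $\alpha=\xi+i\xi'$ and
$\beta=\eta+i\eta'$. These four real vectors lie in a plane, on which the
cyclic shift $R$ is a rotation by $2\pi/3$. The Taylor series has no linear
term, and up to a positive factor
\[
q=3|\xi+\eta|^2-3|\xi'+\eta'|^2+2\mu|\xi+R\eta|^2+2\nu|\xi+R^{-1}\eta|^2.
\]
Let $\xi$ and $\xi'$ be independent standard Gaussian vectors. Put
$\eta'=\xi'$, and let $\eta$ be $\xi$ turned by a fixed angle. Both marginals
are circular. For the best angle,
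\begin{align*}
\frac{\mathbb E\,q}{\mathbb E|\xi|^2}
&=4(\mu+\nu)-6-2\left|3+2\mu e^{2\pi i/3}+2\nu e^{-2\pi i/3}\right|\\
&=4-2\sqrt{\tfrac14+3\left(a-\tfrac52\right)^2}.
\end{align*}
This is negative if $(a-\frac52)^2>\frac54$. So these bound entangled states
yield a key for
\begin{equation}
\frac{5+\sqrt5}2<a\leq4.
\end{equation}
The smallest earlier examples of PPT states with a key that I know of have
local dimension four (Horodecki et al.\ 2008).

\section{Conclusion}

We have shown that, for Gaussian states, entanglement and a positive key rate
are the same property, and that heterodyne data already contain the key.
Neither a positive partial transpose nor Eve's ability to measure jointly
moves the threshold.

Some questions are left open. The proof goes through a chain of limits and
gives no useful bound on the rate, which is presumably very small near the
separable states. I do not know whether homodyne detection, or one-way
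communication, would be enough. Finally, Theorem \ref{local} gives only a
sufficient condition, and the computation above does not decide the remaining
bound entangled states of the qutrit family.

\begin{thebibliography}{99}
\small

\bibitem{} Bargmann, V. (1961). On a Hilbert space of analytic functions and an
associated integral transform. \emph{Comm. Pure Appl. Math.} 14, 187.

\bibitem{} Berta, M., F. Furrer, and V. B. Scholz (2016). The smooth entropy
formalism for von Neumann algebras. \emph{J. Math. Phys.} 57, 015213.

\bibitem{} Curty, M., M. Lewenstein, and N. L\"utkenhaus (2004). Entanglement
as a precondition for secure quantum key distribution. \emph{Phys. Rev. Lett.}
92, 217903.

\bibitem{} Devetak, I. and A. Winter (2005). Distillation of secret key and
entanglement from quantum states. \emph{Proc. R. Soc. A} 461, 207.

\bibitem{} Folland, G. B. (1989). \emph{Harmonic Analysis in Phase Space}.
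Princeton University Press.

\bibitem{} Fuchs, C. A. and C. M. Caves (1995). Mathematical techniques for
quantum communication theory. \emph{Open Syst. Inf. Dyn.} 3, 345.

\bibitem{} Fuchs, C. A. and J. van de Graaf (1999). Cryptographic
distinguishability measures for quantum-mechanical states. \emph{IEEE Trans.
Inf. Theory} 45, 1216.

\bibitem{} Furrer, F., J. \AA berg, and R. Renner (2011). Min- and max-entropy
in infinite dimensions. \emph{Comm. Math. Phys.} 306, 165.

\bibitem{} Giedke, G., L.-M. Duan, J. I. Cirac, and P. Zoller (2001).
Distillability criterion for all bipartite Gaussian states. \emph{Quantum Inf.
Comput.} 1(3), 79.

\bibitem{} Gohari, A., O. G\"unl\"u, and G. Kramer (2020). Coding for positive
rate in the source model key agreement problem. \emph{IEEE Trans. Inf. Theory}
66, 6303.

\bibitem{} Hardy, G. H. (1933). A theorem concerning Fourier transforms.
\emph{J. London Math. Soc.} 8, 227.

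\bibitem{} Holevo, A. S. (2008). Entanglement-breaking channels in infinite
dimensions. \emph{Probl. Inf. Transm.} 44, 171.

\bibitem{} Horodecki, K., M. Horodecki, P. Horodecki, and J. Oppenheim (2005).
Secure key from bound entanglement. \emph{Phys. Rev. Lett.} 94, 160502.

\bibitem{} Horodecki, K., \L. Pankowski, M. Horodecki, and P. Horodecki (2008).
Low-dimensional bound entanglement with one-way distillable cryptographic key.
\emph{IEEE Trans. Inf. Theory} 54, 2621.

\bibitem{} Horodecki, P., M. Horodecki, and R. Horodecki (1999). Bound
entanglement can be activated. \emph{Phys. Rev. Lett.} 82, 1056.

\bibitem{} Hyllus, P. and J. Eisert (2006). Optimal entanglement witnesses for
continuous-variable systems. \emph{New J. Phys.} 8, 51.

\bibitem{} Kargin, V. (2005). On the Chernoff bound for efficiency of quantum
hypothesis testing. \emph{Ann. Statist.} 33, 959. Preprint, 2003.

\bibitem{} Lami, L., L. Mi\v sta, and G. Adesso (2023). Fundamental limitations
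to key distillation from Gaussian states with Gaussian operations. \emph{Phys.
Rev. Research} 5, 033153.

\bibitem{} Li, N. and S. Luo (2013). Entanglement detection via quantum Fisher
information. \emph{Phys. Rev. A} 88, 014301.

\bibitem{} Maurer, U. M. (1993). Secret key agreement by public discussion from
common information. \emph{IEEE Trans. Inf. Theory} 39, 733.

\bibitem{} Mele, F. A., L. Lami, and V. Giovannetti (2025). Maximum tolerable
excess noise in continuous-variable quantum key distribution and improved lower
bound on two-way capacities. \emph{Nature Photonics} 19, 329.

\bibitem{} Navascu\'es, M. and A. Ac\'{\i}n (2005). Gaussian operations and
privacy. \emph{Phys. Rev. A} 72, 012303.

\bibitem{} Navascu\'es, M., J. Bae, J. I. Cirac, M. Lewenstein, A. Sanpera, and
A. Ac\'{\i}n (2005). Quantum key distillation from Gaussian states by Gaussian
operations. \emph{Phys. Rev. Lett.} 94, 010502.

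\bibitem{} OpenAI (2026). Entanglement with zero distillable secret key in
local dimension ten. Preprint, github.com/openai/math.

\bibitem{} Simon, B. (1978). A canonical decomposition for quadratic forms with
applications to monotone convergence theorems. \emph{J. Funct. Anal.} 28, 377.

\bibitem{} Stasiuk, M., N. L\"utkenhaus, and E. Y.-Z. Tan (2022). The quantum
Chernoff divergence in advantage distillation for QKD and DIQKD.
arXiv:2212.06975.

\bibitem{} Sun, S., D. Bhatti, and D. Elkouss (2026). Existence of bound
secrecy in six-state quantum key distribution. arXiv:2611.37185.

\bibitem{} Tan, E. Y.-Z., C. C.-W. Lim, and R. Renner (2020). Advantage
distillation for device-independent quantum key distribution. \emph{Phys. Rev.
Lett.} 124, 020502.

\bibitem{} Weedbrook, C., A. M. Lance, W. P. Bowen, T. Symul, T. C. Ralph, and
P. K. Lam (2004). Quantum cryptography without switching. \emph{Phys. Rev.
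Lett.} 93, 170504.

\bibitem{} Werner, R. F. and M. M. Wolf (2001). Bound entangled Gaussian
states. \emph{Phys. Rev. Lett.} 86, 3658.

\end{thebibliography}

\end{document}
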